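\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Non-uniqueness of global low regularity solutions\\ for nonlinear elastic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider 3-D nonlinear elastic waves without body force, for a class of materials which satisfies the null condition and contains John's semilinear material. For every $s$ below the scaling exponent $5/2$, we construct arbitrarily small, compactly supported data in $H^s\times H^{s-1}$, smooth away from one point, which have a continuum of global solutions of the same regularity. These solutions are $C^1$, have small strain and conserve energy locally. The same holds in $C^{1,\alpha}$ for every $\alpha<1$, and this range is optimal.\\
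\emph{keywords}: Elastic waves; null condition; low regularity; non-uniqueness; parametric resonance.
\end{abstract}

\section{Introduction}
The displacement $u=u(t,x)$ of a homogeneous, isotropic, hyperelastic body filling $\R^3$ obeys
\begin{align}\label{EQ}
\partial_t^2u=\dv DW(\nabla u),
\end{align}
where $W$ is the stored energy function. The linear part of \eqref{EQ} is $\partial_t^2-c_2^2\Delta-(c_1^2-c_2^2)\nabla\nabla\cdot$. It carries pressure waves of speed $c_1$ and slower shear waves of speed $c_2$.

Small smooth solutions are well understood. The Cauchy problem is locally well-posed in $H^s\times H^{s-1}$ for $s>7/2$ \cite{HKM}. John proved that small radial waves can break down \cite{John84} and that small waves exist almost globally \cite{John88}; see also \cite{KS}. Agemi \cite{Agemi} and Sideris \cite{Sideris} obtained global existence under the null condition.

Less is known at low regularity. The sharp results for quasilinear wave equations \cite{Lindblad,ST} suggest the exponent $s=3$ for \eqref{EQ}, while the exponent left invariant by scaling is $s=5/2$. Under the null condition, Hidano and Zha \cite{HZ} constructed a unique global radial solution for small radial data in a weighted $H^3\times H^2$ space. An, Chen and Yin \cite{ACY} showed that shock formation can make the problem ill-posed in $H^3$. For admissible harmonic materials, An, Chen and Yu \cite{ACYu} proved local well-posedness with the divergence part in $H^{3+}$ and the curl part in $H^{4+}$.

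Behind these works lies the question of how rough a wave can be and still be determined by its data. By the theorem of Dafermos \cite{Dafermos} and DiPerna \cite{DiPerna}, a solution with Lipschitz velocity and strain is unique among entropy solutions. The negative results for elastic waves come from convex integration and concern much rougher solutions. Mao and Qu constructed $C^1$ solutions on $\mathbb T^2$ issuing from zero data under a null condition \cite{MQ1}, and non-unique periodic $C^{1,\alpha}$ solutions, for some $\alpha>0$, of a quadratic Lam\'e system \cite{MQ2}. For continuous solutions of 1-D systems, see \cite{CVY}.

In the present paper we show that uniqueness can fail in $H^s(\R^3)$ for every $s<5/2$, and in $C^{1,\alpha}$ for every $\alpha<1$. We do not use convex integration. The data consist of irrotational wave packets accumulating at the origin, and one solution is the corresponding linear pressure wave. In the other solutions a shear wave appears spontaneously at the origin. It is passed from each packet to the next larger one, which lowers its frequency and amplifies it by parametric resonance. We do not compute this shear wave. Instead, each packet is chosen in response to the wave that it receives, and a compactness argument removes the starting scale.

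Several ideas come from earlier work. The resonance of a pressure wave with two shear waves is classical \cite{JK}. Passing a solution from one frequency to the next by oscillating coefficients is the method of the linear counterexamples of Colombini, Jannelli and Spagnolo \cite{CJS}; here the coefficients must be produced by the equation itself. Instability as a source of non-uniqueness appears in \cite{JS,Vishik}, and cascades from fine to coarse scales were used for incompressible fluids in \cite{CP,HQSZ}. The special role of irrotational motions in harmonic materials goes back to John \cite{John60,John66} and is also exploited in \cite{ACYu}. Our treatment of the loss of derivatives is in the spirit of \cite{BS}.

The rest of this section fixes the notation, describes the materials and states the theorem. Section 2 contains the support properties, the energy estimates, and the analysis of a shear wave crossing a plane pressure wave. The theorem is proved in Section 3.

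\subsection{Notation}
We write $\partial=(\partial_t,\nabla)$, $\Box=\partial_t^2-\Delta$, $D=-i\partial$ for symbols of differential operators, and $B_r=\{|x|\le r\}$. We normalize $c_1=1$, $c_2=c$, and assume $0<c^2<3/4$, which means that the shear and bulk moduli are positive. Let $\PP$ be the projection onto divergence-free fields. For a vector field $V$ at time $t$, or for Cauchy data, set
\begin{align}
\|V(t)\|_l=\|\partial V(t)\|_{H^l},\qquad
\cS(V(t))=\big(\|\PP\partial_tV(t)\|_{L^2}^2+c^2\|\nabla\wedge V(t)\|_{L^2}^2\big)^{1/2}.
\end{align}
Thus $\cS$ measures the shear part of $V$. For a matrix $G$, let $I_2(G)=\frac12((\tr G)^2-\tr G^2)$, and define the vector $\omega(G)$ by $\omega(\nabla u)=\nabla\wedge u$.

\subsection{The equations of motion}
Let $W$ be smooth near $G=0$, with $W(QGQ^T)=W(G)$ for all $Q\in O(3)$. Our first assumption is that, for some constants $\gamma_2,\gamma_3$,
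\begin{align}\label{H1}
W(G)=\tfrac12(\tr G)^2+\gamma_2I_2(G)+\gamma_3\det G\quad\text{for symmetric }G.
\end{align}
In particular $W(\rho\,\xi\otimes\xi)=\rho^2/2$ for $|\xi|=1$, so the null condition of \cite{Agemi,Sideris} holds. The second assumption is that a longitudinal strain changes the shear speed:
\begin{align}\label{H2}
m'(0)\ne0,\qquad\text{where}\quad m(\rho)=\partial_b^2W(\rho\,e_1\otimes e_1+b\,e_2\otimes e_1)\big|_{b=0}.
\end{align}

The basic example is John's semilinear material \cite{John60,John66}, which is Hooke's law written for the stretch tensor:
\begin{align}\label{John}
W(G)=c^2|\mathsf e|^2+(\tfrac12-c^2)(\tr\mathsf e)^2,\qquad \mathsf e=\sqrt{(I+G)^T(I+G)}-I.
\end{align}
For symmetric $G$ we have $\mathsf e=G$, which gives \eqref{H1}. For the matrix in \eqref{H2} we have $\tr\mathsf e=\sqrt{(2+\rho)^2+b^2}-2$. This gives $m(\rho)=(2c^2+\rho)/(2+\rho)$ and $m'(0)=(1-c^2)/2$. A second example is the cubic energy of \cite{HZ}. In terms of the constants $d_1,\dots,d_5$ used there, \eqref{H1} means $d_1=2d_3+d_4+d_5=0$, and \eqref{H2} means $d_2\neq0$.

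Put $\Psi=W-\frac12(\tr G)^2-\gamma_2I_2-\gamma_3\det$. Since $I_2$ and $\det$ are null Lagrangians, \eqref{EQ} becomes
\begin{align}\label{EQ2}
\partial_t^2u=\nabla\nabla\cdot u+\dv D\Psi(\nabla u).
\end{align}
The function $\Psi$ vanishes on symmetric matrices. So does $D\Psi$: at a diagonal matrix, the derivatives in the off-diagonal directions vanish by invariance under reflections. Hence $u=\nabla\phi$ solves \eqref{EQ2} whenever $\Box\phi=0$. Moreover, for symmetric $S$ there is a symmetric matrix $A(S)$ with
\[
D^2\Psi(S)[G,G]=\omega(G)\cdot A(S)\omega(G),\qquad A(0)=c^2I.
\]
By isotropy, in any orthonormal frame,
\begin{align}\label{Aplane}
A(\rho\,e_1\otimes e_1)={\rm diag}\big(\tilde m(\rho),m(\rho),m(\rho)\big)
\end{align}
for some smooth $\tilde m$. Finally, $\widetilde W=\frac12(\tr G)^2-c^2I_2+\Psi$ differs from $W$ by a null Lagrangian. It is uniformly convex near $0$, because its quadratic part is $\frac{c^2}2|G|^2+\frac{1-c^2}2(\tr G)^2$.

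\subsection{Non-uniqueness theorem}
\begin{thm}\label{main}
Assume \eqref{H1} and \eqref{H2}. Let $\varepsilon>0$ and
\[
0<\alpha<1,\qquad 2\le s<\frac{5-\alpha}{2}.
\]
Then there are curl-free data $(u_0,u_1)$, supported in $B_1$ and smooth away from the origin, numbers $T,\sigma_0>0$, and weak solutions $u^\sigma$, $0\le\sigma\le\sigma_0$, of \eqref{EQ} on $[0,\infty)\times\R^3$, all with the data $(u_0,u_1)$, such that the following hold.
\begin{itemize}
\item[\rm(i)] $u^\sigma\in C([0,\infty);H^s)\cap C^1([0,\infty);H^{s-1})$ and
\[
\|\partial u^\sigma\|_{C^{\alpha}([0,\infty)\times\R^3)}+\sup_{t\ge0}\|\partial u^\sigma(t)\|_{H^{s-1}}\le\varepsilon .
\]
\item[\rm(ii)] $\cS(u^\sigma(T))=\sigma$. In particular, the solutions are distinct.
\item[\rm(iii)] Each $u^\sigma$ is a limit in $C^1_{\rm loc}$ of smooth global solutions whose data converge to $(u_0,u_1)$ in $H^s\times H^{s-1}$ and in $C^{1,\alpha}\times C^\alpha$. In particular,
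\[
\partial_t\big(\tfrac12|\partial_tu^\sigma|^2+W(\nabla u^\sigma)\big)=\nabla\cdot\big(DW(\nabla u^\sigma)^T\partial_tu^\sigma\big).
\]
\end{itemize}
\end{thm}

\begin{rem}
Small $\alpha$ gives every $s<5/2$, and $s=2$ gives every $\alpha<1$. The statement is false for $\alpha=1$ and small $\varepsilon$, by \cite{Dafermos,DiPerna} applied to the convex entropy $\frac12|\partial_tu|^2+\widetilde W$. By {\rm(iii)}, uniqueness is restored neither by the entropy condition nor by admitting only limits of smooth solutions.
\end{rem}

\begin{rem}
Assumption \eqref{H1} is stronger than the null condition. We do not know whether the null condition and \eqref{H2} suffice, nor whether uniqueness can fail for some $s\geq5/2$.
\end{rem}

\section{Preliminaries}
Let $S=S(t,x)$ be a smooth field of small symmetric matrices. We study the equation
\begin{align}\label{NL}
\partial_t^2V=\nabla\nabla\cdot V+\dv D\Psi(S+\nabla V)
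\end{align}
and its linearization
\begin{align}\label{LIN}
\partial_t^2U=\nabla\nabla\cdot U-\nabla\wedge\big(A(S)\nabla\wedge U\big).
\end{align}
If $\Box\phi=0$ and $V$ solves \eqref{NL} with $S=\nabla^2\phi$, then $\nabla\phi+V$ solves \eqref{EQ}. In this section all data are smooth and compactly supported.

\subsection{Support properties}
Since $D\Psi$ vanishes on symmetric matrices, we have the following \emph{locality property}: a solution of \eqref{NL} or \eqref{LIN} remains a solution if $S$ is changed outside the support of its curl. Fix $c<c''<c'<1$ and put
\[
\kappa=(1-c')^{-1},\qquad \cK=\{(t,x):t\ge0,\ |x|\le c't\}.
\]
Throughout, $|S|\le\varepsilon_0$, and $|\nabla V|\le\varepsilon_0$ for solutions of \eqref{NL}. Here $\varepsilon_0$ is a small constant depending only on $W,c',c''$.

\begin{Lemma}\label{support}
Let $V$ solve \eqref{NL} or \eqref{LIN}. Suppose that its data at $t_0$ are supported in $B_{r_1}$, and their curls in $B_{r_2}$, where $r_2\le r_1$. Then $V(t)$ is supported in $B_{r_1+|t-t_0|}$, and $\nabla\wedge V(t)$ in $B_{r_2+c''|t-t_0|}$.
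\end{Lemma}
\begin{proof}
Let $\omega=\nabla\wedge V$. For \eqref{NL}, let $A$ be evaluated at $S+\frac12(\nabla V+\nabla V^T)$, and expand $D\Psi$ around this matrix. The remainder is smooth and vanishes to second order at $\omega=0$. Thus, for both equations,
\[
\partial_t^2\omega+\nabla\wedge\nabla\wedge(A\omega)=O(|\omega|+|\nabla\omega|),
\]
with a locally bounded constant. Put $H=A\omega$. As $\nabla\cdot(A^{-1}H)=0$,
\[
A^{-1}\partial_t^2H+\nabla\wedge\nabla\wedge H-c^4A^{-1}\nabla\nabla\cdot(A^{-1}H)=O(|H|+|\partial H|).
\]
The principal part is symmetric, and it differs from $c^{-2}\partial_t^2-\Delta$ by $O(\varepsilon_0)$. The energy estimate in cones of slope $c''$ gives the claim for $\omega$. The claim for $V$ follows because $\Box V=0$ outside the support of $\omega$.
\end{proof}

\subsection{Energy estimates}
In the next lemma, only the first derivatives of $S$ enter exponentially.

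\begin{Lemma}\label{energy}
For each $l\ge5$ there is $C_l$ with the following property. Let $I$ be an interval of length at most $1$ and $t_0\in I$. Suppose that $P\ge2$ and $|\nabla^jS|\le P$ for $j\le l+1$, and put
\[
\Lambda=\Big(P\exp\int_I\|\partial S\|_{L^\infty}dt\Big)^{C_l}.
\]
Then the following hold for $t\in I$.
\begin{itemize}
\item[\rm(i)] Solutions of \eqref{LIN} satisfy $\|U(t)\|_l\le\Lambda\|U(t_0)\|_l$.
\item[\rm(ii)] If $\|V(t_0)\|_l\le\Lambda^{-2}$, then \eqref{NL} has a smooth solution on $I$, and $\|V(t)\|_l\le\Lambda\|V(t_0)\|_l$.
\item[\rm(iii)] Let $V$ be as in {\rm(ii)}. Let $\widetilde V$ solve \eqref{NL} with $\sup_I\|\widetilde V\|_{l+1}\le\Lambda^{-1}$, and let $\widetilde U$ solve \eqref{LIN} with the data of $\widetilde V$. Then
\[
\|(V-\widetilde V)(t)\|_l\le\Lambda\|(V-\widetilde V)(t_0)\|_l,\qquad
\|(\widetilde V-\widetilde U)(t)\|_l\le\Lambda\sup_I\|\widetilde V\|_{l+1}^2 .
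\]
\end{itemize}
\end{Lemma}
\begin{proof}
See Appendix A.
\end{proof}

For \eqref{LIN}, the pair $((I-\PP)\partial_tU,\nabla\cdot U)$ solves the free acoustic system, so its $H^l$ norms are constant. The shear part $(\PP\partial_tU,\nabla\wedge U)$ solves
\begin{align}\label{Max}
\partial_tE=-\nabla\wedge(A(S)\omega),\qquad \partial_t\omega=\nabla\wedge E .
\end{align}
This is a symmetric hyperbolic system with speeds at most $c'$. Its energy identity gives
\begin{align}\label{shearenergy}
\cS(U(t))\ge C^{-1}\exp\Big(-C\int_{t_0}^t\|\partial_tS\|_{L^\infty}\Big)\cS(U(t_0)),\qquad t\geq t_0 .
\end{align}

We will also use the theorem of Agemi \cite{Agemi} and Sideris \cite[Theorem 1.1]{Sideris} in the following form.\footnote{The proof in \cite{Sideris} is written for the quadratic part of the nonlinearity; as noted there, the higher order terms are inessential. We use this result only to continue the solutions beyond the time $T$.}
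\begin{Lemma}\label{AS}
Assume the null condition. For each $\eta>0$ there is $\eta'>0$ such that smooth data supported in $B_1$ with $\|V(t_0)\|_{10}\le\eta'$ give a smooth solution of \eqref{EQ} for all $t\geq t_0$, and $\sup_t\|V(t)\|_6\le\eta$.
\end{Lemma}

\subsection{Shear waves crossing a plane pressure wave}
Let $q=t-x_1$ and $S=\rho(q)e_1\otimes e_1$. For a solution $Y=(E,\omega)$ of \eqref{Max}, use $(q,x)$ as coordinates. Let $\widehat Y(q,K)$ be the Fourier transform in $x$ on the hyperplane $q={\rm const}$, so that $(\partial_t,\partial_1)$ becomes $(\partial_q,iK_1-\partial_q)$. After a rotation about $e_1$ we may assume $K=(K_1,K_2,0)$. By \eqref{Aplane}, the system splits into
\begin{align}
&\widehat E_1'=-iK_2m\widehat\omega_3,\quad(\widehat E_2+m\widehat\omega_3)'=iK_1m\widehat\omega_3,\quad(\widehat E_2+\widehat\omega_3)'=iK_1\widehat E_2-iK_2\widehat E_1,\label{sysI}\\
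&\widehat\omega_1'=iK_2\widehat E_3,\quad(\widehat\omega_2-\widehat E_3)'=-iK_1\widehat E_3,\quad(\widehat E_3-m\widehat\omega_2)'=-iK_1m\widehat\omega_2+iK_2\tilde m\widehat\omega_1 .\label{sysII}
\end{align}
Since $m\ne1$, we can take the differentiated expressions as unknowns. Each of \eqref{sysI} and \eqref{sysII} then has the form $X'=i|K|\mathcal H(\rho,K/|K|)X$, with a smooth real $3\times3$ matrix $\mathcal H$. For $\rho=0$, the eigenvalues of $|K|\mathcal H$ are the roots of
\[
\tau\big(\tau^2-c^2(K_1-\tau)^2-c^2K_2^2\big).
\]
They are real and simple for $K\neq0$, and they remain so for $|\rho|\le\varepsilon_0$.

The first lemma shows that high frequencies are not amplified.

\begin{Lemma}\label{adiabatic}
Let $q_0<q_1$, and let integrals and suprema be taken over $[q_0,q_1]$. Then
\[
|\widehat Y(q_1,K)|\le Ce^{C\int|\rho'|}|\widehat Y(q_0,K)|.
\]
If $|K|\ge C\sup|\rho'|+\int(|\rho''|+|\rho'|^2)$, then $|\widehat Y(q_1,K)|\le C|\widehat Y(q_0,K)|$.
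\end{Lemma}
\begin{proof}
In a basis of eigenvectors of $\mathcal H$, the system reads $Z'=i|K|\mathsf D(\rho)Z+\rho'\mathsf B(\rho)Z$, with $\mathsf D$ real and diagonal. This gives the first bound. Multiplying the eigenvectors by suitable functions of $\rho$, we make the diagonal of $\mathsf B$ vanish. Since the eigenvalues are simple, we can then solve $i[\mathsf D,\mathsf C]=\mathsf B$. All these matrices are smooth in $\rho$, uniformly in $K/|K|$. The vector $\widetilde Z=Z+|K|^{-1}\rho'\mathsf CZ$ is comparable to $Z$ and satisfies
\[
\widetilde Z'=i|K|\mathsf D\widetilde Z+O\big(|K|^{-1}(|\rho''|+|\rho'|^2)|Z|\big).
\]
Gronwall's inequality gives the second bound.
\end{proof}

The second lemma describes the resonance. Fix a real $h\in C_0^\infty((0,1))$ with $\int h''(z)e^{2\pi iz}dz\ne0$. Given $\lambda,a>0$ and $N\in\mathbb N$, put $q_j=q_0+j/\lambda$ and
\begin{align}\label{pump}
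f_3(q)=\pm a\lambda^{-2}\sum_{j=0}^{N-1}h\big(\lambda(q-q_j)\big),\qquad
k=\frac{\pi(1+c)}{c}\lambda,\qquad K_*=(1-c)k\,e_1 .
\end{align}

\begin{Lemma}\label{resonance}
There is $\nu>0$ such that the following holds for small $a$ and $\rho=f_3''$. Given $\widehat Y(q_0,K_*)$, the sign in \eqref{pump} can be chosen so that, for all $N$,
\[
|\widehat Y(q_N,K_*)|\ge C^{-1}e^{\nu aN}\big|(\widehat E_2,\widehat\omega_3)(q_0,K_*)\big| .
\]
\end{Lemma}
\begin{proof}
For $K=K_*$, \eqref{sysI} shows that $X=(\widehat E_2+m\widehat\omega_3,(1-m)\widehat\omega_3)$ solves
\[
X'=iK_1\begin{pmatrix}0&\beta\\1&-2\beta\end{pmatrix}X,\qquad \beta(\rho)=\frac{m(\rho)}{1-m(\rho)}.
\]
By \eqref{H2}, $\beta'(0)\ne0$. The eigenvalues $\tau_\pm$ of the matrix are the roots of $\tau^2+2\beta\tau-\beta$. The right eigenvectors are $(-\tau_\mp,1)^T$, and the left eigenvectors are $(1,\tau_\pm)$. Evaluate all of these at $\rho=0$. Then $\tau_+-\tau_-=2c/(1-c^2)$, so that $K_1(\tau_+-\tau_-)=2\pi\lambda$.

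In this eigenbasis, the derivative of the matrix with respect to $\beta$ has the off-diagonal entries $n_\pm=\pm(1-2\tau_\pm)/(\tau_+-\tau_-)$. Since $(1-2\tau_+)(1-2\tau_-)=1$, we have $n_+n_-<0$. By Duhamel's formula, the map $X(q_j)\mapsto X(q_{j+1})$ is independent of $j$ and equals
\[
e^{iK_1\tau_+/\lambda}\big(I\pm a\mathcal J+O(a^2)\big).
\]
The diagonal of $\mathcal J$ vanishes because $\int h''=0$. Its other entries are
\[
\frac{2\pi i\beta'(0)}{\tau_+-\tau_-}\,n_\pm\int h''(z)e^{\mp2\pi iz}dz .
\]
Their product is positive, so $\mathcal J$ has eigenvalues $\pm2\nu$ for some $\nu>0$. One of the two spectral components of $X(q_0)$ has length at least $|X(q_0)|/2$. Choose the sign for which this component is expanded. The corresponding eigenvalue of the map has modulus $1+2\nu a+O(a^2)\ge e^{\nu a}$, and its spectral projection differs from that of $\mathcal J$ by $O(a)$. The lemma follows.
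\end{proof}

\section{Proof of Theorem \ref{main}}
Fix $\theta$ with $2s-4<\theta<1-\alpha$. With a constant $C_0$ to be chosen, put
\begin{align}\label{par}
\lambda_n=e^{n^2},\qquad\delta_n=e^{-n^4},\qquad t_n=(1400\kappa^4)^{-n}\lambda_n^{-\theta},\qquad a_n=\frac{C_0n^3}{\lambda_nt_n}.
\end{align}
For large $n$ we have $t_n\ge\lambda_n^{-1}$ and $\lambda_n^{-1}\le a_n\le\lambda_n^{-(1-\theta)/2}$. The ratio $\delta_n/\delta_{n+1}=e^{4n^3+O(n^2)}$ exceeds every fixed power of $\lambda_n$, but it is smaller than every fixed positive power of $\delta_n^{-1}$.

We call smooth Cauchy data \emph{admissible at time $t$} if they are supported in $B_{2t}$ and their curls are supported in $B_{c't}$. By Lemma \ref{support}, admissibility is preserved forward in time. The heart of the proof is the following linear statement.

\begin{proposition}\label{step}
There are constants $C_0,C_1$, and for each integer $M\ge10$ a number $L\ge M$, such that the following holds for all large $n$ (depending on $M$). Let $\cU$ be a set of data, admissible at time $t_{n+1}$, with
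\begin{align}\label{input}
\sup_{U\in\cU}\|U\|_M\le\lambda_{n+1}^{L+1}\delta_{n+1},\qquad\sup_{U\in\cU}\cS(U)\ge\delta_{n+1}.
\end{align}
Then there is a smooth solution of $\Box\phi=0$ with these properties.
\begin{itemize}
\item[\rm(a)] Its data at $t=0$ are supported in $\{2t_{n+1}\le|x|\le t_n\}$, and each of their derivatives has a bound independent of $\cU$. Moreover, $\phi=0$ near $\cK\cap\{t\ge t_n\}$.
\item[\rm(b)] $\int_0^{t_n}\|\partial\nabla^2\phi\|_{L^\infty}dt\le C_1n^3$, and for $1\le j\le M+4$ and all $t$,
\[
\|\partial^j\phi(t)\|_{L^\infty}\le Cn^2a_n\lambda_n^{j-2},\qquad\|\partial^j\phi(t)\|_{L^2}\le Ca_n\lambda_n^{j-2}t_n^{3/2}.
\]
\item[\rm(c)] The solutions of \eqref{LIN} with $S=\nabla^2\phi$ and data in $\cU$ at time $t_{n+1}$ satisfy
\[
\sup_{U\in\cU}\|U(t_n)\|_M\le\lambda_n^{L}\delta_n,\qquad\sup_{U\in\cU}\cS(U(t_n))\ge2\delta_n .
\]
\end{itemize}
\end{proposition}

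We prove this in Sections 3.1--3.3. There we write $\lambda=\lambda_n$, $a=a_n$, $\delta=\delta_{n+1}$ and $t_-=t_{n+1}$. The notation $X\preceq Y$ means $X\le\lambda^CY$ for large $n$, where $C$ may depend on $M$ and $L$ but not on $n$ or $\cU$. Put
\[
T_1=12\kappa^2t_-,\qquad d=\frac{t_n}{16\kappa^2},\qquad T_2=2\kappa d .
\]
By \eqref{par}, $7T_1\le d$. We first prescribe $S$ as a sum of plane waves on $[t_-,T_1]$ and on $[T_1,T_2]$. We then cut these waves off.

\subsection{Transfer to the resonant frequency}
Choose $U_*\in\cU$ with $\cS(U_*)\ge\delta/2$. Given a positive orthonormal frame, let $U_*$ evolve by \eqref{LIN} with $S=\rho(t,x_1)e_1\otimes e_1$. By \eqref{Max} and \eqref{Aplane}, the function $b(t,x_1)=\int(\nabla\wedge U_*)\cdot e_3\,dx_2dx_3$ solves
\begin{align}\label{beq}
\partial_t^2b=\partial_1^2\big(m(\rho)b\big).
\end{align}
With $k$ as in \eqref{pump}, put
\[
\psi=e^{ik(x_1-ct)},\qquad[b]=\int(\psi\,\partial_tb-b\,\partial_t\psi)\,dx_1\Big|_{t=T_1}.
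\]
We show that two very weak pressure waves can move a definite fraction of $U_*$ to the frequency $k$. Let $p=t+x_1$ and $I=(2t_-,12\kappa t_-)$.

\begin{Lemma}\label{transfer}
There are a frame and real $f_1,f_2\in C_0^\infty(I)$, with $\|f_i\|_{C^{M+8}}\le\lambda^{-3}$ and $\|f_i\|_{C^j}\le C(n,j)$ for all $j$, such that $|[b]|\succeq\delta$ for $\rho=f_1''(q)+f_2''(p)$.
\end{Lemma}
\begin{proof}
Write $m(\rho)=c^2+m_1\rho+m_2\rho^2+O(\rho^3)$, where $m_1\ne0$, and let $L_c=\partial_t^2-c^2\partial_1^2$.

\emph{Step 1. A polynomial.} Define
\begin{align*}
&\ell_1(\mu)=(1-c)\mu\big((1+c)\mu-2ck\big),\qquad\ell_2(\mu)=(1+c)\mu\big((1-c)\mu-2ck\big),\\
&\Pi(\mu_1,\mu_2)=\mu_1^2\mu_2^2\Big((k+\mu_2)^2\ell_1(\mu_1)+(k-\mu_1)^2\ell_2(\mu_2)+\frac{2m_2}{m_1^2}\ell_1(\mu_1)\ell_2(\mu_2)\Big).
\end{align*}
By homogeneity, $\Pi(\frac{1+c}2y,-\frac{1-c}2y)=k^8\Pi_0(y/k)$, where the polynomial $\Pi_0$ depends only on $W$. At $y=4ck/(1+c)^2$ we have $\ell_1=0$, $\ell_2>0$ and $\mu_1\ne k$. Hence $\Pi_0\not\equiv0$, whatever the value of $m_2$.

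\emph{Step 2. The frame.} Let $\omega=\nabla\wedge U_*$. At $t=t_-$,
\[
\delta^2/4\le\cS(U_*)^2=(2\pi)^{-3}\int\big(|\xi|^{-2}|\partial_t\widehat\omega|^2+c^2|\widehat\omega|^2\big)d\xi .
\]
By \eqref{input}, the region $|\xi|>\lambda^{C'}$ contributes at most $\delta^2/16$ if $C'$ is large. The integrand is $\preceq\delta^2$ pointwise, because $U_*$ is supported in $B_1$. Consider the set of $\xi$ with $|\xi|\le\lambda^{C'}$ for which $|\xi|$ or $|\Pi_0(1+|\xi|/k)|$ is less than $\lambda^{-C''}$. For large $C''$, its measure is less than any prescribed power of $\lambda^{-1}$, so it also contributes at most $\delta^2/16$. Hence there is $\xi$ such that, with $k_0=|\xi|$,
\[
1\preceq k_0\preceq1,\qquad|\Pi_0(1+k_0/k)|\succeq1,\qquad|\widehat\omega(t_-,\xi)|+|\partial_t\widehat\omega(t_-,\xi)|\succeq\delta .
\]
Take $e_1=\xi/k_0$. The last two vectors are orthogonal to $e_1$, so we can choose $e_3$ such that their $e_3$-components obey the same lower bound. Let $b_0$ be the solution of \eqref{beq} for $\rho=0$. Then
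\[
\int b_0e^{-ik_0x_1}dx_1=w_+e^{-ick_0t}+w_-e^{ick_0t},\qquad|w_+|+|w_-|\succeq\delta .
\]
Replacing $\xi$ by $-\xi$ interchanges $|w_+|$ and $|w_-|$. We may therefore assume $|w_+|\succeq\delta$.

\emph{Step 3. The mixed second variation.} For complex functions $g_1(q),g_2(p)$ in $C_0^\infty(I)$, solve
\[
L_cb_i=m_1\partial_1^2(g_ib_0)\quad(i=1,2),\qquad
L_cb_{12}=\partial_1^2\big(m_1g_1b_2+m_1g_2b_1+2m_2g_1g_2b_0\big)
\]
with zero data at $t_-$. All these functions are supported in $|x_1|\le c't$. On this set $t/\kappa\le p,q\le2t$, so $p,q\notin I$ when $t=t_-$ or $t=T_1$. Define the bilinear form
\[
\cB(g_1,g_2)=[b_{12}]=\iint\partial_1^2\psi\,\big(m_1g_1b_2+m_1g_2b_1+2m_2g_1g_2b_0\big),
\]
where the integral is over $[t_-,T_1]\times\R$. Given $\Phi_1(q),\Phi_2(p)$ in $C_0^\infty(I)$, take
\begin{align}\label{gi}
g_i=(m_1k^2)^{-1}\ell_i(D)\Phi_i''.
\end{align}
A direct computation gives $m_1g_i\partial_1^2\psi=L_c(\psi\Phi_i'')$. Integrating by parts, with no boundary terms, we get
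\begin{align}\label{form}
\cB(g_1,g_2)&=\iint b_0\big(m_1g_2\partial_1^2(\psi\Phi_1'')+m_1g_1\partial_1^2(\psi\Phi_2'')+2m_2g_1g_2\partial_1^2\psi\big)\nonumber\\
&=-k^{-2}\iint b_0\,\psi\;\Pi(D_q,D_p)(\Phi_1\Phi_2).
\end{align}

\emph{Step 4. The choice of $\Phi_i$.} Let $\mu_1=\frac{1+c}2(k+k_0)$ and $\mu_2=-\frac{1-c}2(k+k_0)$, so that
\[
\psi e^{i(\mu_1q+\mu_2p)}=e^{-ik_0(x_1-ct)}.
\]
Take $\zeta\in C_0^\infty(I)$ equal to $1$ on $[3t_-,11\kappa t_-]$, and $\vartheta_1\in C_0^\infty((4\kappa t_-,5\kappa t_-))$ with integral $1$. Both are obtained by rescaling fixed functions. Put $\vartheta=(D_t+2ck_0)\vartheta_1$. For $\varsigma\in\R$, let $\cB_\varsigma$ be the value of \eqref{form} for $\Phi_i(z)=\zeta(z)e^{i(\mu_i+\varsigma/2)z}$.

Multiply $\cB_\varsigma$ by $\widehat\vartheta(\varsigma)/2\pi$ and integrate in $\varsigma$. This replaces $\Phi_1\Phi_2$ in \eqref{form} by $\zeta(q)\zeta(p)\vartheta(t)e^{i(\mu_1q+\mu_2p)}$. Near the support of $\vartheta b_0$ we have $\zeta(q)\zeta(p)=1$. Hence
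\begin{align*}
\frac1{2\pi}\int\widehat\vartheta(\varsigma)\cB_\varsigma\,d\varsigma
&=-k^{-2}\int(w_++w_-e^{2ick_0t})\,\Pi\big(\mu_1+\tfrac12D_t,\mu_2+\tfrac12D_t\big)\vartheta\,dt\\
&=-2ck_0k^6\,\Pi_0(1+k_0/k)\,w_+ ,
\end{align*}
since the factor $D_t+2ck_0$ removes the term containing $w_-$. The modulus of the result is $\succeq\delta$. On the other hand, $|\cB_\varsigma|\preceq\delta(1+|\varsigma|)^8$ and $|\widehat\vartheta(\varsigma)|\preceq(1+|\varsigma|)^{-10}$. So there is $\varsigma$ with $|\varsigma|\preceq1$ and $|\cB_\varsigma|\succeq\delta$.

By \eqref{gi}, each $g_i$ is the second derivative of a function in $C_0^\infty(I)$. Take real or imaginary parts and divide by a power of $\lambda$. We obtain real $F_1,F_2\in C_0^\infty(I)$ with $\|F_i\|_{C^{M+8}}\le1$, $\|F_i\|_{C^j}\le C(n,j)$ and $|\cB(F_1'',F_2'')|\succeq\delta$.

\emph{Step 5. Expansion.} Let $\rho=\eta_1F_1''(q)+\eta_2F_2''(p)$, with $|\eta_1|=|\eta_2|=\eta$ small. By the energy estimate for \eqref{beq}, $[b]$ differs from its Taylor polynomial of degree two in $(\eta_1,\eta_2)$ by a quantity $\preceq\eta^3\delta$. The coefficient of $\eta_1\eta_2$ is $\cB(F_1'',F_2'')$. Summing over the four choices of signs,
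\[
\Big|\sum{\rm sgn}(\eta_1\eta_2)\,[b]-4\eta^2\cB(F_1'',F_2'')\Big|\preceq\eta^3\delta .
\]
Take $\eta=\lambda^{-C}$ with $C\ge3$ large. Then $|[b]|\succeq\delta$ for one choice of signs, and we set $f_i=\eta_iF_i$.
\end{proof}

From now on we use this frame. We evolve every $U\in\cU$ on $[t_-,T_1]$ with this $\rho$. By Lemma \ref{energy},
\begin{align}\label{atT1}
\sup_{U\in\cU}\|U(T_1)\|_M\preceq\delta .
\end{align}

\subsection{Amplification}
For $t\ge T_1$ take $S=f_3''(q)e_1\otimes e_1$, where $f_3$ is given by \eqref{pump} with $q_0=4T_1$ and $N\le\lambda d$. For $U\in\cU$, put
\[
Y=(E,\omega),\qquad E=\PP\partial_tU+(I-\PP)\partial_tU(T_1),\qquad\omega=\nabla\wedge U .
\]
Then $Y$ solves \eqref{Max}, and its data at $T_1$ are supported in $B_{2T_1}$. Hence $Y$ is supported in $|x|\le2T_1+c'(t-T_1)$. This set lies in $q\le3T_1<q_0$ when $t=T_1$, and in $q\ge2d-2T_1>q_N$ when $t=T_2$. So the wave crosses the whole slab $q_0\le q\le q_N$ between these two times. We set $Y=0$ on $\{t<T_1,\ q\ge q_0\}$.

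Outside the slab, \eqref{Max} has constant coefficients and speeds at most $c<1$. The energy flux through a hyperplane $q={\rm const}$ is therefore comparable to the energy density. On such a hyperplane, as on $t={\rm const}$, the equation expresses transversal derivatives by tangential ones. Applying the energy identity to the derivatives of $Y$, we get
\begin{align}\label{flux}
\|Y\|_{H^l(q=q_0)}\simeq\|Y(T_1)\|_{H^l},\qquad\|Y\|_{H^l(q=q_N)}\simeq\|Y(T_2)\|_{H^l},\qquad0\le l\le M.
\end{align}

Consider $U_*$ and let $v=\int E_2\,dx_2dx_3$. Then $\partial_tb=\partial_1v$, so
\[
[b]=ik\int(cb-v)\psi\,dx_1\Big|_{t=T_1}.
\]
In the region $q\le q_0$, both $cb-v$ and $\psi$ are functions of $x_1-ct$. On $q=q_0$ we have $\psi=e^{-ickq_0}e^{iK_*\cdot x}$. Since $Y$ is real, it follows that
\[
|(c\widehat\omega_3-\widehat E_2)(q_0,K_*)|=\frac{|[b]|}{(1-c)k}\succeq\delta .
\]
We choose the sign in $f_3$ by applying Lemma \ref{resonance} to $U_*$.

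It remains to choose $N$. Let $\cN_j=\sup_{U\in\cU}\|Y\|_{L^2(q=q_j)}$. By \eqref{sysI} and \eqref{sysII}, this does not depend on $N$ as long as $N\ge j$. We have
\[
\cN_0\preceq\delta,\qquad\cN_{j+1}\le C\cN_j,\qquad\cN_j\succeq e^{\nu aj}\delta .
\]
The first bound follows from \eqref{atT1} and \eqref{flux}, and the second from Lemma \ref{adiabatic}. The third follows from Lemma \ref{resonance}, since $Y$ is supported in $|x|\leq1$ on $q=q_j$. Now $a\lambda d=C_0n^3/(16\kappa^2)$. With $C_0=100\kappa^2/\nu$ we have $\nu a\lfloor\lambda d\rfloor\ge6n^3$, while $\delta_n/\delta=e^{4n^3+O(n^2)}$. So there is a first $N\le\lambda d$ with $\cN_N\ge\lambda\delta_n$. For this $N$,
\begin{align}\label{stop}
\lambda\delta_n\le\cN_N\le C\lambda\delta_n .
\end{align}

For $\rho=f_3''$ we have
\[
\sup|\rho'|+\int(|\rho''|+|\rho'|^2)\le Ca\lambda(1+N)\le Cn^3\lambda .
\]
Thus the second bound of Lemma \ref{adiabatic} applies when $|K|\ge\lambda^2$. Using \eqref{stop} for $|K|\le\lambda^2$, we obtain for every $U\in\cU$
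\[
\|Y\|_{H^M(q=q_N)}\le C\lambda^{2M+1}\delta_n+C\|Y\|_{H^M(q=q_0)}.
\]
The last term is $\preceq\delta$, hence less than $\delta_n$ for large $n$. The same is true of the $H^M$ norms of $(I-\PP)E$ and of the acoustic part of $U$, which are constant in time. By \eqref{flux} and \eqref{stop}, we conclude that
\begin{align}\label{atT2}
\sup_{U\in\cU}\|U(T_2)\|_M\le\lambda^{2M+2}\delta_n,\qquad\sup_{U\in\cU}\cS(U(T_2))\ge C^{-1}\lambda\delta_n .
\end{align}
Note that the exponent $2M+2$ does not depend on $L$.

\subsection{Localization of the pressure wave}
Let $R=2T_2=t_n/(4\kappa)$ and $x'=(x_2,x_3)$. Fix $\chi\in C_0^\infty(\{|x'|<2\})$ with $\chi=1$ for $|x'|\le1$. Put
\[
F=f_1(q)+f_3(q)+f_2(p),\qquad\widetilde\phi=\chi(x'/R)F .
\]
Let $\phi$ solve $\Box\phi=0$ with the data of $\widetilde\phi$ at $t=0$. The difference $r=\phi-\widetilde\phi$ has zero data and satisfies
\begin{align}\label{req}
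\Box r=R^{-2}(\Delta\chi)(x'/R)F .
\end{align}

The data of $\phi$ are supported in $2t_-\le|x|\le3R$. By the strong Huygens principle, $\phi=0$ where $t-|x|>3R$. On $\cK\cap\{t\ge t_n\}$ we have $t-|x|\ge4R$. Together with the bounds in Lemma \ref{transfer}, this proves (a).

Next we prove (b). The modulus of $\widehat f_3(\xi_1)$ is $a\lambda^{-3}|\widehat h(\xi_1/\lambda)|$ times that of a Dirichlet kernel with $N\le\lambda$ terms. The integral of this kernel over a period is $O(\log\lambda)=O(n^2)$. Using also Lemma \ref{transfer} and $a\ge\lambda^{-1}$, we get
\begin{align}\label{wiener}
\int|\xi_1|^j|\widehat f_i(\xi_1)|\,d\xi_1\le Cn^2a\lambda^{j-2},\qquad i=1,2,3,\quad0\le j\le M+4 .
\end{align}
The Fourier representation of $\phi$ and the inequality $|\xi_1|\le|\xi|$ give
\[
|\widehat{\partial^j\phi}(t,\xi)|\le C|\xi|^jR^2|\widehat\chi(R\xi')|\sum_{i=1}^3|\widehat f_i(\xi_1)| .
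\]
Since $R^{-1}\le\lambda$, the $L^\infty$ bounds in (b) follow from \eqref{wiener}. The $L^2$ bounds follow from conservation of energy. In the same way, Duhamel's formula for \eqref{req} gives
\begin{align}\label{rbound}
\|\partial\nabla^jr(t)\|_{L^\infty}\le Ct_n^{-1}n^2a\lambda^{j-2},\qquad0\le t\le t_n,\quad 0\le j\le M+3 .
\end{align}
In particular, $\int_0^{t_n}\|\partial\nabla^2r\|_{L^\infty}dt\le Cn^2a\le1$. Direct differentiation gives $|\partial\nabla^2\widetilde\phi|\le Ca\lambda=CC_0n^3/t_n$, with $C$ independent of $M$. This completes the proof of (b).

Finally we prove (c). The source in \eqref{req} is supported in $|x'|\ge R$, so $\phi=F$ near $\cK\cap\{t\le T_2\}$. On $\cK$, the terms $f_1,f_2$ vanish for $t\ge T_1$, and $f_3$ vanishes for $t\le T_1$ and for $t\ge T_2$. The curl of each $U$ is supported in $\cK$. By locality, the solutions of \eqref{LIN} with $S=\nabla^2\phi$ coincide on $[t_-,T_2]$ with those constructed above. On $[T_2,t_n]$ they solve \eqref{LIN} with $S=\nabla^2r$.

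On this last interval we apply \eqref{shearenergy} and Lemma \ref{energy}(i), with $P=\lambda^{M+3}$, using \eqref{rbound}. Then \eqref{atT2} gives (c) with $L=2M+3+(M+3)C_M$. This proves Proposition \ref{step}. \qed

\subsection{The nonlinear iteration}
Choose an integer $J\ge2$ with $4J\ge C_{10}(C_1+1)+1$, where $C_{10}$ is the constant of Lemma \ref{energy} for $l=10$. Put $M=10+4J$. This choice is possible because $C_1$ does not depend on $M$. Let $n_0$ be large and $T=t_{n_0}$.

Fix $N>n_0$; from now on $N$ denotes the starting index. We construct waves $\phi_{N-1},\dots,\phi_{n_0}$ and smooth fields $V^z$, $0\le z\le1$, on $[t_N,T]$. The induction hypothesis at time $t_n$ is that the data of $V^z$ are admissible, and that there are admissible data $U^z$ with
\begin{align}\label{ind}
\begin{gathered}
\|U^z\|_M\le\lambda_n^{L+1}\delta_n,\qquad\|U^z\|_{M+1}\le\delta_n^{2/3},\qquad\sup_z\cS(U^z)\ge\delta_n,\\
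\|V^z(t_n)-U^z\|_{10}\le\delta_n^J .
\end{gathered}
\end{align}
To start, fix a divergence-free $\Phi\in C_0^\infty(B_{c'})$ with $\|\Phi\|_{L^2}=1$. At time $t_N$, let both $V^z$ and $U^z$ have the data $(0,z\delta_Nt_N^{-3/2}\Phi(x/t_N))$. Since $t_N^{-1}\le\lambda_N$ and $L\ge M$, \eqref{ind} holds.

Assume \eqref{ind} at time $t_{n+1}$. Let $\phi_n$ be given by Proposition \ref{step} for $\cU=\{U^z\}$, and take $S=\nabla^2\phi_n$ on $[t_{n+1},t_n]$. By (b), Lemma \ref{energy} applies for $l\le M+1$ with $P=\lambda_n^{M+3}$, and
\[
\Lambda\le\exp\big(C_l(C_1+1)n^3\big).
\]
Continue $V^z$ by \eqref{NL}. Let $\widetilde V^z$ and $\widetilde U^z$ solve \eqref{NL} and \eqref{LIN}, respectively, with the data $U^z$. We apply Lemma \ref{energy} with $l=M+1$, $l=M$ and $l=10$ in turn. It shows that these solutions exist on $[t_{n+1},t_n]$ and satisfy
\begin{align}
&\|\widetilde V^z\|_{M+1}\le e^{Cn^3}\delta_{n+1}^{2/3},\qquad\|\widetilde V^z-\widetilde U^z\|_M\le e^{Cn^3}\delta_{n+1}^{4/3}=o(\delta_n),\label{it1}\\
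&\|V^z-\widetilde V^z\|_{10}\le e^{(4J-1)n^3}\delta_{n+1}^J\le\tfrac12\delta_n^J .\label{it2}
\end{align}
In particular,
\begin{align}\label{Vsmall}
\|V^z(t)\|_{10}\le\delta_n^{1/2},\qquad t_{n+1}\le t\le t_n .
\end{align}
By (c) and \eqref{it1}, $\|\widetilde V^z(t_n)\|_M\le2\lambda_n^L\delta_n$ and $\sup_z\cS(\widetilde V^z(t_n))\ge\frac32\delta_n$.

We regain the lost derivative by smoothing. Fix a kernel in $C_0^\infty(B_1)$ with integral $1$ whose moments of orders $1,\dots,M$ vanish. Let the new $U^z$ be the data of $\widetilde V^z$ at $t_n$, mollified with this kernel at the scale $\delta_n^{1/4}$. Then
\[
\|U^z\|_M+\delta_n^{1/4}\|U^z\|_{M+1}\le C\lambda_n^L\delta_n,\qquad
\|U^z-\widetilde V^z(t_n)\|_{10}\le C\delta_n^{(M-10)/4}\lambda_n^L\delta_n\le\tfrac12\delta_n^J .
\]
With \eqref{it2}, this gives \eqref{ind} at time $t_n$. By Lemma \ref{support}, the supports of $\widetilde V^z(t_n)$ and of its curl lie inside the admissible balls with a margin of at least $(c'-c'')t_n/2$. This exceeds $\delta_n^{1/4}$, so $U^z$ is admissible. The induction is complete.

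By continuous dependence on the data, $z\mapsto\cS(V^z(T))$ is continuous. It vanishes at $z=0$, and by \eqref{ind} its supremum exceeds $\sigma_0:=\delta_{n_0}/2$. Thus for every $\sigma\in[0,\sigma_0]$ there is $z$ with $\cS(V^z(T))=\sigma$. We denote this $V^z$ by $V^{N,\sigma}$, and we write $\phi_n^N$ for $\phi_n$. The waves $\phi_n^N$ do not depend on $\sigma$.

\subsection{Conclusion of the proof}
We extend $V^{N,\sigma}$ to $[0,t_N]$ and to $[T,\infty)$ by solving \eqref{NL} with $S=0$, which is the equation \eqref{EQ}. On $[0,t_N]$, Lemma \ref{energy} gives $\|V^{N,\sigma}\|_{10}\le\delta_N^{1/2}$. On $[T,\infty)$, Lemma \ref{AS} and \eqref{Vsmall} show that the solution exists and that $\|V^{N,\sigma}\|_6$ is as small as we wish if $n_0$ is large. Put
\[
\phi^N=\sum_{n_0\le n<N}\phi_n^N,\qquad u^{N,\sigma}=\nabla\phi^N+V^{N,\sigma}.
\]

We claim that $u^{N,\sigma}$ is a smooth solution of \eqref{EQ} for $t\ge0$. By Lemma \ref{support}, the curl of $V^{N,\sigma}$ is supported in $\cK$ for $t\ge t_N$, and in $|x|<2t_N-t$ for $t\le t_N$. By (a), $\phi_n^N$ vanishes for $|x|<2t_{n+1}-t$, and near $\cK$ for $t\ge t_n$. So on the support of this curl, $\nabla^2\phi^N$ equals $\nabla^2\phi_n^N$ for $t_{n+1}\le t\le t_n$, and it vanishes for $t\notin[t_N,T]$. The claim follows by locality.

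By (b) and interpolation,
\begin{align*}
\|\partial\nabla\phi_n^N\|_{C^\alpha(\R^{1+3})}&\le Cn^2a_n\lambda_n^\alpha\le Cn^5(1400\kappa^4)^n\lambda_n^{\alpha+\theta-1},\\
\sup_t\big(\|\nabla\phi_n^N\|_{H^s}+\|\partial_t\nabla\phi_n^N\|_{H^{s-1}}\big)&\le Ca_n\lambda_n^{s-1}t_n^{3/2}\le Cn^3\lambda_n^{s-2-\theta/2}.
\end{align*}
Both bounds are independent of $N$, and both are summable in $n$ by the choice of $\theta$. Their sums over $n\ge n_0$ tend to $0$ as $n_0\to\infty$.

By (a) and a diagonal argument, there is a sequence $N\to\infty$ along which the data of $\phi_n^N$ converge in $C_0^\infty$ for every $n$. Let $\phi_n$ be the limiting waves, and put
\[
\phi=\sum_{n\ge n_0}\phi_n,\qquad(u_0,u_1)=(\nabla\phi,\partial_t\nabla\phi)\big|_{t=0}.
\]
Then $\nabla\phi^N\to\nabla\phi$ in $C^1_{\rm loc}$, and the data converge in the norms of (iii). The data $(u_0,u_1)$ are curl-free and supported in $B_T\subset B_1$. They are smooth away from the origin, where the sum is locally finite.

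Now fix $\sigma$. On $[t_{n+1},t_n]$, the equation \eqref{NL}, the bound (b) and \eqref{Vsmall} give $|\partial^2V^{N,\sigma}|\le C\lambda_n\delta_n^{1/2}$. Together with the bounds on the two remaining intervals, this shows that $\partial V^{N,\sigma}$ is small in $W^{1,\infty}([0,\infty)\times\R^3)$ and in $L^\infty_tH^6_x$, uniformly in $N$. On bounded time intervals the supports are uniformly bounded. Along a further subsequence, $V^{N,\sigma}$ therefore converges in $C^1_{\rm loc}$ to some $V^\sigma$ with the same bounds, and $\cS(V^\sigma(T))=\sigma$. The data of $V^{N,\sigma}$ at $t=0$ tend to zero in $H^{11}\times H^{10}$.

Put $u^\sigma=\nabla\phi+V^\sigma$. It has the data $(u_0,u_1)$, which do not depend on $\sigma$. It is a $C^1_{\rm loc}$ limit of the smooth solutions $u^{N,\sigma}$, so it satisfies \eqref{EQ} and the energy identity in the sense of distributions. This proves (iii). Since $\nabla\phi$ has no shear part, (ii) holds. The bounds above give (i) if $n_0$ is large; the continuity of $V^\sigma$ in time follows by interpolation. The proof of Theorem \ref{main} is complete. \qed

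\appendix
\section{Proof of Lemma \ref{energy}}
Equation \eqref{NL} can be written as
\[
\partial_t^2V=\dv\big(D\widetilde W(S+\nabla V)-D\widetilde W(S)\big),
\]
and \eqref{LIN} as $\partial_t^2U=\dv(D^2\widetilde W(S)\nabla U)$. The tensor $D^2\widetilde W$ is symmetric and uniformly positive.

Let $V,\widetilde V$ be two solutions of \eqref{NL}. Put $Z=V-\widetilde V$ and $\eta=\|V\|_l+\|\widetilde V\|_{l+1}$, and suppose $\eta\le1$. For a spatial derivative $\nabla^\gamma$ of order $j\le l$,
\[
\partial_t^2\nabla^\gamma Z-\dv\big(D^2\widetilde W(S+\nabla V)\nabla\nabla^\gamma Z\big)=F_\gamma,
\]
where, with the convention $\|Z\|_{-1}=0$,
\begin{align}\label{comm}
\|F_\gamma\|_{L^2}\le C\|\nabla S\|_{L^\infty}\|Z\|_j+CP^{l+1}\big(\|Z\|_{j-1}+\eta\|Z\|_l\big).
\end{align}
Indeed, the terms linear in $(V,\widetilde V)$ form the commutator of $\nabla^\gamma$ with $\dv(D^2\widetilde W(S)\nabla\,\cdot\,)$. In it, the terms with $j+1$ derivatives on $Z$ carry exactly one derivative of $S$. This accounts for the first two terms in \eqref{comm}. The remaining terms are at least quadratic and vanish with $Z$. They contain at most $l+1$ derivatives of $V$ or $Z$, and at most $l+2$ derivatives of $\widetilde V$. The Moser inequalities bound them by the last term.

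Define
\[
\mathcal E_j^2=\sum_{|\gamma|=j}\int\Big(|\partial_t\nabla^\gamma Z|^2+D^2\widetilde W(S+\nabla V)[\nabla\nabla^\gamma Z,\nabla\nabla^\gamma Z]\Big)dx,\qquad
\mathcal E=\sum_{j=0}^lP^{-(l+1)j}\mathcal E_j .
\]
The energy identity and \eqref{comm} give
\[
|\mathcal E'|\le C\big(\|\partial S\|_{L^\infty}+1+P^{(l+1)^2}\eta\big)\mathcal E .
\]
As long as $\eta\le P^{-(l+1)^2}$, Gronwall's inequality yields $\|Z(t)\|_l\le\Lambda\|Z(t_0)\|_l$, provided $C_l$ is large. Taking $\widetilde V=0$, we obtain (ii) from the local existence theorem \cite{HKM} and a continuity argument. The first estimate in (iii) follows as well.

The same computation without the quadratic terms proves (i). It also proves the version of (i) with a source term in $L^1_tH^l_x$. Finally, $\widetilde V-\widetilde U$ has zero data and solves \eqref{LIN} with a source whose $H^l$ norm is at most $CP^{l+1}\|\widetilde V\|_{l+1}^2$. After increasing $C_l$, this gives the second estimate in (iii). \qed

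\end{document}
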